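\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{main}{Main Theorem}
\newtheorem{conj}{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title[The diameter of permutation groups]{A bound of $n^{O(\log n)}$ on the diameter of transitive permutation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The diameter $\diam(G)$ of a finite group $G$ is the largest diameter of a
connected Cayley graph of $G$. For $G=\Sym(n)$ and $G=\Alt(n)$ it is conjectured
to be at most a fixed power of $n$. The best bound until now,
$\exp(O((\log n)^4\log\log n))$, is due to Helfgott and Seress and depends on
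the Classification of Finite Simple Groups. We prove that
\[\diam(G)\le \exp\left(O((\log n)^2)\right)\]
for these groups. The proof is elementary and does not use the Classification.
Through a known reduction, which does use it, the same bound follows for every
transitive permutation group of degree $n$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Groups and their diameters}
Let $G$ be a finite group generated by a set $A$. The {\em Cayley graph}
$\Gamma(G,A)$ has the elements of $G$ as vertices, with $g$ joined to $ga$ for
each $a\in A$. Its diameter is the number of factors from $A\cup A^{-1}$ that
one needs in order to write every element of $G$. We denote by $\diam(G)$ the
maximum of $\diam(\Gamma(G,A))$ over all generating sets $A$. The central
problem about this quantity is the following.

\begin{conj}[Babai; see {\cite[Conj.~1.7]{BS92}}]\label{conj:babai}
There is an absolute constant $C$ such that $\diam(G)\le(\log|G|)^C$ for every
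non-abelian finite simple group $G$.
\end{conj}

The conjecture is known for groups of Lie type of bounded rank, by work of
Helfgott \cite{Hel08}, Breuillard, Green and Tao \cite{BGT}, and Pyber and
Szab\'o \cite{PS}. For $\Alt(n)$ it asks for a bound polynomial in $n$. Such
bounds have been proved for random generators \cite{BH}, \cite{HSZ}, and for
generating sets containing a non-trivial element that moves at most $0.63n$
points \cite{BBS}, \cite{BGHHSS}.

For arbitrary generators of $G=\Sym(n)$ or $\Alt(n)$, Babai and Seress
\cite{BS88} obtained the bound $\exp((1+o(1))\sqrt{n\log n})$. Helfgott and
Seress \cite{HS} reduced it to
\begin{equation}\label{eq:HS}
\diam(G)\le \exp\left(O((\log n)^4\log\log n)\right).
\end{equation}
This has remained the best known estimate; see \cite[\S1]{EMST} for a recent
account. Its proof depends on the Classification of Finite Simple Groups, as
does Helfgott's later proof of a slightly weaker bound \cite{Hel18}. In
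\cite[\S1]{Hel18} Helfgott raises the problems of lowering the exponent $4$ and
of removing the Classification. Dona \cite{Dona} gave a conditional result
towards the second, with a bound weaker than \eqref{eq:HS}.

\subsection{Statement of results}
We address both problems.

\begin{main}
If $G$ is $\Sym(n)$ or $\Alt(n)$, then
\[\diam(G)\le\exp\left(O((\log n)^2)\right).\]
More precisely, $\diam(G)\le n^{63\log n}$ once $n$ exceeds an absolute
constant.
\end{main}

The proof is self-contained, and we have not tried to optimize the constant.
Conjecture~\ref{conj:babai} for $\Alt(n)$ remains open.

To pass to other permutation groups we use a theorem of Eberhard, Maini,
Sabatini and Tracey, which rests on the Classification. For a non-abelian
simple group $S$, let $\mu(S)$ be the least index of a proper subgroup.

\begin{thm}[{\cite[Cor.~1.5]{EMST}}]\label{thm:EMST}
Let $G\le\Sym(n)$ be transitive. Suppose that $\theta\ge1$ and that
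$\diam(S)\le\mu(S)^\theta$ for every non-abelian composition factor $S$ of $G$.
Then $\diam(G)\ll n^{32+7\theta}$, with an absolute implied constant.
\end{thm}

We shall deduce the following at the end of \S\ref{sec:main}. Here too the best
previous bound was \eqref{eq:HS}.

\begin{cor}\label{cor:transitive}
Every transitive permutation group $G$ of degree $n$ satisfies
$\diam(G)\le\exp(O((\log n)^2))$.
\end{cor}

Let $\overrightarrow{\diam}(G)$ be defined like $\diam(G)$, but with inverses of
generators not allowed as factors. Babai \cite[Cor.~2.3]{Bab06} showed that
$\overrightarrow{\diam}(G)\ll\diam(G)(\log|G|)^2$ for all finite groups. Since
$\log|G|\le n\log n$ when $G\le \Sym(n)$, we get a directed version at once.

\begin{cor}\label{cor:directed}
Every transitive permutation group $G$ of degree $n$ satisfies
$\overrightarrow{\diam}(G)\le\exp(O((\log n)^2))$.
\end{cor}

\subsection{General approach}
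We measure progress by how transitive the short words in $A$ are {\em on
average}. Choose at random a set $T$ of $k$ points and two further points $x$,
$y$. Is there a word of length at most $L$ that fixes every point of $T$ and
takes $x$ to $y$? Let $\beta(k,L)$ be the probability that there is not. We
show that $\beta$ can be kept small while $k$ increases from about $\log n$ to
a constant multiple of $n$.

We never need to know which subgroup is generated by the short words fixing
$T$. For this reason the proof needs neither structure theory nor an induction
on $n$.

\subsection{Relation to previous work}
Several ingredients come from \cite{HS} and its sources. Pyber \cite{Pyb93}
used stabilizer chains with long orbits to produce large setwise stabilizers.
Helfgott and Seress carried this over from groups to sets, and did the same for
Bochert's construction of a $3$-cycle \cite{Boch}. Our
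Lemmas~\ref{lem:chain}--\ref{lem:cycle} are versions of these arguments; compare
\cite[Lemmas 3.7, 3.12, 3.17, 3.18]{HS}. The idea of letting a random walk stand
in for a uniform permutation on short tuples is taken from Babai, Beals and
Seress \cite{BBS}.

The new ingredient is the {\em amplification lemma}
(Proposition~\ref{prop:amp}), together with the iteration that it makes
possible. Like the splitting lemma of Babai \cite{Bab82} and its version for
sets \cite[Prop.~5.2]{HS}, it shows that pointwise stabilizers have long orbits.
The splitting lemma changes the number of stabilized points by a factor of order
$\log n$, whereas the amplification lemma gives up only a small fraction of
them. The ``creation'' and ``descent'' steps of \cite{HS} are then no longer
needed.

The tools in the proof of the amplification lemma are standard. They are the
eigenspaces of the Johnson scheme \cite{Del}, the separation of low and high
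degrees familiar from the analysis of Boolean functions \cite{OD}, and the
argument of the expander mixing lemma \cite{HLW}.

\subsection{Outline}
Suppose that $\beta(k,L)\le 1/(4k)$. One round of the iteration has three
steps.

First, a stabilizer chain shows that words of length $kL$ send a typical
$k$-tuple to at least a proportion $2^{-k}$ of all $k$-tuples.

Second, we add $j\approx(k\log k)/(3\log n)$ arbitrary points, obtaining a set
$U$ of size $u=k+j$. This costs a factor of at most $n^j\le k^{k/3}$, so short
words still induce more than $u!/\lfloor u/2\rfloor!$ permutations of $U$.
Bochert's argument then gives a short word that acts on $U$ as a $3$-cycle. This
word fixes $u-3$ points of $U$ and moves a point of $U$ to another. Hence, for
sets $T$ of size $u-3$, the question above has a positive answer with
probability at least $u^{-3}$.

Third, we raise this probability from $u^{-3}$ to nearly $1$. A positive answer
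for $(T,x,y)$ survives two operations: deleting points of $T$, and moving the
whole triple by a short word. Deleting about $3j/4$ random points damps the
components of degree greater than $s\approx24\log n$ of a function of $T$. A
random word of length $\ell=n^{O(s)}$ damps the non-constant components of
degree at most $s$. The two operations together therefore mix well. We conclude
that $\beta(k',10kL)\le1/(4k')$ with $k'\approx k+j/4$.

The long random word enters only by conjugation, so its length is {\em added} to
the current length. Each round thus increases $\log L$ by $O(\log k)$, while it
increases $\log k$ by $\gg(\log k)/(\log n)$. Summing over all rounds, $\log L$
grows by $O((\log n)^2)$. In the last round $U$ is the whole domain, and the
second step yields a true $3$-cycle.

\section{Notation}\label{sec:notation}
Logarithms are natural. We put $[n]=\{1,\dots,n\}$ and $(n)_k=n!/(n-k)!$, and
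let $\Sym(n)$ act on $[n]$ on the right: $x^{gh}=(x^g)^h$. The identity is $e$,
and $\supp(g)$ is the set of points moved by $g$. A {\em $k$-set} is a set with
$k$ elements, and a {\em $k$-tuple} always has distinct entries.

For $A\subseteq\Sym(n)$ and an integer $L\ge0$, the set of products of $L$
elements of $A$ is denoted by $A^L$. For $\Sigma\subseteq[n]$, we write
$A_\Sigma$ for the set of elements of $A$ that map $\Sigma$ to itself, and
$A_{(\Sigma)}$ for the set of those that fix each of its points. We write
$A|_\Sigma$ for the set of restrictions $g|_\Sigma:\Sigma\to[n]$ with $g\in A$;
here $\Sigma$ need not be invariant.

For a finite set $X$, let $L^2(X)$ be the space of real functions on $X$ with
the inner product $\langle f,h\rangle=|X|^{-1}\sum_{\xi\in X}f(\xi)h(\xi)$ and
the associated norm. The functions of mean zero form the subspace $L^2_0(X)$.
The notations $f\ll g$ and $f=O(g)$ are synonymous, and all implied constants
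are absolute.

{\em Throughout \S\S\ref{sec:prelim}--\ref{sec:amp}, $A$ is a subset of
$\Sym(n)$ with $A=A^{-1}$ and $e\in A$.} In particular $A^L\subseteq A^{L+1}$.

\section{Preliminaries on sets and stabilizers}\label{sec:prelim}

\subsection{Linked triples}
For $0\le k\le n-2$, let
\[X_k=\{(T,x,y):\ T\subseteq[n],\ |T|=k,\ x,y\in[n]\setminus T,\ x\ne y\}.\]
The group $\Sym(n)$ acts transitively on $X_k$. Call $(T,x,y)$ {\em $L$-linked}
if $x^z=y$ for some $z\in(A^L)_{(T)}$. Define
\[\beta(k,L)=\frac{|\{\xi\in X_k:\ \xi\text{ is not $L$-linked}\}|}{|X_k|}.\]
Clearly $\beta(k,L)$ is non-increasing in $L$. We record three other simple
properties.

\begin{lem}\label{lem:basic}
\leavevmode
\begin{enumerate}
\item[(a)] If $(T,x,y)$ is $L$-linked, $g\in A^\ell$ and $S\subseteq T^g$, then
$(S,x^g,y^g)$ is $(L+2\ell)$-linked.
\item[(b)] If $0\le i\le k\le n-2$, then $\beta(i,L)\le\beta(k,L)$.
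\item[(c)] If $\langle A\rangle$ is $t$-transitive, where $1\le t\le n-1$, then
any $t$-tuple is taken to any other by an element of $A^{n^t}$. In particular,
$\beta(t-1,n^t)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) If $z\in(A^L)_{(T)}$ takes $x$ to $y$, then $g^{-1}zg\in A^{L+2\ell}$ fixes
$T^g$ pointwise and takes $x^g$ to $y^g$.

(b) Choose $(T,x,y)\in X_k$ uniformly, and then an $i$-set $S\subseteq T$
uniformly. The triple $(S,x,y)$ is uniform in $X_i$, and it is $L$-linked
whenever $(T,x,y)$ is.

(c) The graph on $t$-tuples whose edges are given by the action of $A$ is
connected and has at most $n^t$ vertices. For the last claim, list $T$ as
$\alpha_1,\dots,\alpha_{t-1}$ and take $(\alpha_1,\dots,\alpha_{t-1},x)$ to
$(\alpha_1,\dots,\alpha_{t-1},y)$.
\end{proof}

\subsection{Stabilizer chains}
If nearly all triples are linked, then a random sequence of points gives a
stabilizer chain with long orbits. The counting in the second half of the next
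proof is that of \cite[Lem.~3.17]{HS}.

\begin{lem}\label{lem:chain}
Let $1\le k\le n-2$, and suppose that $\beta(k,L)\le1/(4k)$. Then at least half
of the $k$-sets $\Sigma\subseteq[n]$ satisfy
\[\left|A^{kL}|_\Sigma\right|\ge2^{-k}(n)_k.\]
\end{lem}
\begin{proof}
Choose a $k$-tuple $(\alpha_1,\dots,\alpha_k)$ uniformly, and put
$\Sigma_i=\{\alpha_1,\dots,\alpha_i\}$, with $\Sigma_0=\emptyset$. For
$1\le i\le k$, let $p_i$ be the proportion of the $n-i$ points
$y\notin\Sigma_i$ for which $(\Sigma_{i-1},\alpha_i,y)$ is not $L$-linked. The
expectation of $p_i$ is $\beta(i-1,L)$, which is at most $1/(4k)$ by
Lemma~\ref{lem:basic}(b). By Markov's inequality and a union bound, with
probability at least $1/2$ we have $p_i\le1/2$ for all $i$.

Fix a tuple for which this holds. The elements of $(A^L)_{(\Sigma_{i-1})}$ take
$\alpha_i$ to itself and to at least $(n-i)/2$ other points. So we can choose
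$S_i\subseteq(A^L)_{(\Sigma_{i-1})}$ with $|S_i|\ge(n-i+1)/2$ whose elements
take $\alpha_i$ to pairwise distinct points.

Consider a product $g=g_kg_{k-1}\cdots g_1\in A^{kL}$ with $g_i\in S_i$. Since
$g_k,\dots,g_{i+1}$ fix $\alpha_i$, we have
\[\alpha_i^{g}=\alpha_i^{g_ig_{i-1}\cdots g_1}.\]
Thus $\alpha_i^g$ and $g_1,\dots,g_{i-1}$ together determine $g_i$. By
induction, $g|_{\Sigma_k}$ determines all of the factors. It follows that
$|A^{kL}|_{\Sigma_k}|\ge\prod_i|S_i|\ge2^{-k}(n)_k$. As $\Sigma_k$ is a uniform
random $k$-set, the lemma is proved.
\end{proof}

\subsection{Large subsets of a symmetric group}
The next lemma is the main step of Bochert's theorem
\cite{Boch}, \cite[Thm.~3.3B]{DM}. That it works for sets was observed in the
proof of \cite[Lem.~3.12]{HS}. No transitivity is required.

\begin{lem}\label{lem:bochert}
Let $U$ be a $u$-set, and let $Y\subseteq\Sym(U)$ with
$|Y|>u!/\lfloor u/2\rfloor!$. Then there are $g,h\in YY^{-1}$ such that
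$g^{-1}h^{-1}gh$ is a $3$-cycle.
\end{lem}
\begin{proof}
Put $Z=YY^{-1}$, and let $\Delta\subseteq U$ be a set of least size with
$Z_{(\Delta)}=\{e\}$. Distinct elements of $Y$ have distinct restrictions to
$\Delta$, so $|Y|\le u!/(u-|\Delta|)!$. This forces
$u-|\Delta|<\lfloor u/2\rfloor$, and hence $|U\setminus\Delta|<|\Delta|$.

By minimality, some $g\in Z\setminus\{e\}$ fixes $U\setminus\Delta$ pointwise.
Pick $\alpha\in\supp(g)\subseteq\Delta$. By minimality again, some
$h\in Z\setminus\{e\}$ fixes $\Delta\setminus\{\alpha\}$ pointwise. It must
move $\alpha$, because $Z_{(\Delta)}=\{e\}$. So
$\supp(g)\cap\supp(h)=\{\alpha\}$. The commutator of two permutations whose
supports meet in exactly one point is a $3$-cycle.
\end{proof}

This lemma tolerates a very small density. We exploit that by applying it to a
set $U$ considerably larger than the set $\Sigma$ about which we have
information.

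\begin{lem}\label{lem:cycle}
Let $\Sigma\subseteq U\subseteq[n]$, with $|\Sigma|=k$ and $|U|=u$. Suppose that
$|A^L|_\Sigma|\ge2^{-k}(n)_k$ and that
\begin{equation}\label{eq:room}
2^kn^{u-k}<\lfloor u/2\rfloor!.
\end{equation}
Then some element of $(A^{8L})_U$ acts on $U$ as a $3$-cycle.
\end{lem}
\begin{proof}
The set $A^L|_U$ consists of at least $2^{-k}(n)_k$ injections $U\to[n]$. There
are $(n)_u/u!$ possible images. Hence some image $U'$ is shared by at least
\[\frac{2^{-k}(n)_k\,u!}{(n)_u}\ge\frac{u!}{2^kn^{u-k}}
>\frac{u!}{\lfloor u/2\rfloor!}\]
of these injections. Let $B=\{g\in A^L:U^g=U'\}$, fix $g_0\in B$, and put
$Y=(Bg_0^{-1})|_U\subseteq\Sym(U)$. Then
$|Y|=|B|_U|>u!/\lfloor u/2\rfloor!$. Moreover $YY^{-1}=(BB^{-1})|_U$ and
$BB^{-1}\subseteq(A^{2L})_U$. The result now follows from
Lemma~\ref{lem:bochert}.
\end{proof}

Together, the last three lemmas give linked triples with more than $k$ fixed
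points, although only a small proportion of them.

\begin{prop}\label{prop:few}
Let $3\le k\le n-2$ and $k\le u\le n$. Suppose that $\beta(k,L)\le1/(4k)$ and
that \eqref{eq:room} holds. Then, for at least half of the $u$-sets
$U\subseteq[n]$, some element of $(A^{8kL})_U$ acts on $U$ as a $3$-cycle.
Furthermore,
\begin{equation}\label{eq:few}
1-\beta(u-3,8kL)\ge u^{-3}.
\end{equation}
\end{prop}
\begin{proof}
A uniform $k$-subset of a uniform $u$-set is a uniform $k$-set. So at least half
of the $u$-sets contain a set $\Sigma$ as in Lemma~\ref{lem:chain}. For these,
Lemma~\ref{lem:cycle} applies with $kL$ in place of $L$. This proves the first
assertion.

Now choose a $u$-set $U$ uniformly, and then a $3$-tuple $(x,y,w)$ in $U$
uniformly. Put $T=U\setminus\{x,y,w\}$. By symmetry, $(T,x,y)$ is uniform in
$X_{u-3}$. Each $3$-cycle on $U$ is written as $(x\,y\,w)$ for three of the
$(u)_3$ tuples. So, with probability at least $3/(2(u)_3)\ge u^{-3}$, an element
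of $A^{8kL}$ acts on $U$ as $(x\,y\,w)$. In that event $(T,x,y)$ is
$8kL$-linked.
\end{proof}

\section{Random walks and averages over subsets}\label{sec:walks}
We need spectral estimates for two averaging operators. Both are classical, and
we include the short proofs.

\subsection{Random walks}
Whenever $\langle A\rangle$ acts on a finite set $X$, we define the operator $P$
of the lazy random walk on $L^2(X)$ by
\begin{equation}\label{eq:P}
(Pf)(\xi)=\frac12f(\xi)+\frac1{2|A|}\sum_{a\in A}f(\xi^a).
\end{equation}
Since $A=A^{-1}$, it is self-adjoint, with eigenvalues in $[0,1]$. It fixes the
constant functions. The value $(P^\ell f)(\xi)$ is a convex combination of the
values $f(\xi^g)$ with $g\in A^\ell$. The following crude bound is of the kind
used in \cite[\S2]{BBS} and \cite[\S4.1]{HS}.

\begin{lem}\label{lem:gap}
If $\langle A\rangle$ is transitive on $X$, then every eigenvalue of $P$ on
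$L^2_0(X)$ is at most $1-1/(4|A||X|^2)$.
\end{lem}
\begin{proof}
Let $f\in L_0^2(X)$ satisfy $Pf=\lambda f$ and $\sum_\xi f(\xi)^2=1$. Then
\begin{equation}\label{eq:dirichlet}
1-\lambda=\frac1{4|A|}\sum_{\xi\in X}\sum_{a\in A}
\left(f(\xi)-f(\xi^a)\right)^2.
\end{equation}
There is a point $\xi_0$ with $|f(\xi_0)|\ge|X|^{-1/2}$. As $f$ has mean zero,
there is also a point $\xi_1$ with $f(\xi_0)f(\xi_1)\le0$. Join $\xi_0$ to
$\xi_1$ by a shortest path of steps $\xi\mapsto\xi^a$, $a\in A$. It has fewer
than $|X|$ steps, and $f$ changes by at least $|X|^{-1/2}$ between its ends. By
Cauchy--Schwarz, these steps contribute at least $|X|^{-2}$ to the double sum in
\eqref{eq:dirichlet}.
\end{proof}

\subsection{Averages over subsets}
Let $\Omega$ be an $N$-set. For $0\le r\le N$, let $M_r$ be the space $L^2$ of
the set of $r$-subsets of $\Omega$. For $k\le m$, define $E_{k,m}:M_k\to M_m$ by
\[(E_{k,m}f)(T)=\binom mk^{-1}\sum_{S\subseteq T,\ |S|=k}f(S).\]
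This operator preserves means and does not increase norms. It is the composite
of the operators $E_{r,r+1}$ for $k\le r<m$.

We think of $E_{s,k}M_s$ as the space of functions of degree at most $s$ on
$k$-sets. The next lemma says that averaging shrinks the functions orthogonal to
this space. We use the method of raising and lowering operators; see
\cite{Del}, \cite{Sta}.

\begin{lem}\label{lem:slice}
Let $1\le s\le k\le m\le N$, and let $f\in M_k$ be orthogonal to $E_{s,k}M_s$.
Then
\[\|E_{k,m}f\|^2\le\exp\left(-\frac{s(m-k)}m\right)\|f\|^2.\]
\end{lem}
\begin{proof}
Put $M_{-1}=M_{N+1}=0$. Define $R:M_r\to M_{r+1}$ and $D:M_r\to M_{r-1}$ by
\[(R\phi)(T)=\sum_{x\in T}\phi(T\setminus\{x\}),\qquad
(D\phi)(T)=\sum_{x\in\Omega\setminus T}\phi(T\cup\{x\}).\]
They are adjoint with respect to the unnormalized inner products
$(\phi,\psi)=\sum_T\phi(T)\psi(T)$. Expanding both sides shows that
$DR-RD=(N-2r)I$ on $M_r$.

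Let $H_i$ be the kernel of $D$ on $M_i$. For $h\in H_i$, the commutation
relation and induction on $t$ give
\[DR^{t+1}h=(t+1)(N-2i-t)R^th\qquad(0\le t\le N-i).\]
Put $M_{r,i}=R^{r-i}H_i$ for $0\le i\le r$; some of these spaces may be zero.
Then $RM_{r,i}=M_{r+1,i}$, and
\begin{equation}\label{eq:scalar}
DR\text{ acts on }M_{r,i}\text{ as the scalar }(r+1-i)(N-r-i).
\end{equation}

By adjointness, $M_r$ is the orthogonal sum of $H_r=M_{r,r}$ and $RM_{r-1}$. By
\eqref{eq:scalar}, $R$ takes mutually orthogonal spaces $M_{r-1,i}$ to mutually
orthogonal spaces. Induction on $r$ therefore gives an orthogonal decomposition
\[M_r=\bigoplus_{i=0}^rM_{r,i}.\]
In particular $E_{s,k}M_s=R^{k-s}M_s=\bigoplus_{i\le s}M_{k,i}$, and so $f$ lies
in $\bigoplus_{i>s}M_{k,i}$.

Let $k\le r<m$ and $\phi\in M_{r,i}$, with $i>s$. We have $E_{r,r+1}=R/(r+1)$
and $\binom Nr/\binom N{r+1}=(r+1)/(N-r)$. Returning to the normalized norms, we
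get from \eqref{eq:scalar} that
\[\|E_{r,r+1}\phi\|^2=\frac{(r+1-i)(N-r-i)}{(r+1)(N-r)}\,\|\phi\|^2
\le\left(1-\frac sm\right)\|\phi\|^2.\]
By orthogonality, the same inequality holds for every
$\phi\in\bigoplus_{i>s}M_{r,i}$, and $E_{r,r+1}$ maps this space into
$\bigoplus_{i>s}M_{r+1,i}$. Applying it $m-k$ times proves the lemma.
\end{proof}

\section{The amplification lemma}\label{sec:amp}
We can now prove the key statement. If a non-negligible proportion of the
triples in $X_m$ are linked, then almost all triples in $X_k$ are linked, for
$k$ slightly smaller than $m$. Note that the extra length $2\ell$ does not
depend on $k$, $m$ or $L$. The random walk has to mix only on $X_s$, which will
be far smaller than $X_k$.

\begin{prop}[Amplification Lemma]\label{prop:amp}
Let $1\le s\le k\le m\le n-2$. Suppose that $\langle A\rangle$ is
$(s+2)$-transitive and that $|A|\le n^2$. Put $\ell=4n^{2s+7}$. Then, for every
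$L$,
\[\bigl(1-\beta(m,L)\bigr)\cdot\beta(k,L+2\ell)
\le4\exp\left(-\frac{s(m-k)}m\right).\]
\end{prop}
\begin{proof}
For $r\le r'\le n-2$, define $E_{r,r'}:L^2(X_r)\to L^2(X_{r'})$ by
\[(E_{r,r'}\phi)(T,x,y)=\binom{r'}{r}^{-1}\sum_{S\subseteq T,\ |S|=r}\phi(S,x,y).\]
For each fixed pair $(x,y)$, this is the operator of \S\ref{sec:walks} for
$\Omega=[n]\setminus\{x,y\}$. It preserves means and does not increase norms.
It commutes with the action of $\Sym(n)$, and hence with the operator $P$ of
\eqref{eq:P}.

Let $h\in L^2(X_m)$ be the indicator function of the $L$-linked triples. Let
$f\in L^2(X_k)$ be the indicator function of the triples that are not
$(L+2\ell)$-linked. Their means are $\delta=1-\beta(m,L)$ and
$\beta=\beta(k,L+2\ell)$, so $\|h\|=\sqrt\delta$ and $\|f\|=\sqrt\beta$. If
$h(\xi)=1$, then Lemma~\ref{lem:basic}(a) gives $(E_{k,m}f)(\xi^g)=0$ for every
$g\in A^\ell$. Therefore
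\begin{equation}\label{eq:zero}
\langle h,P^\ell E_{k,m}f\rangle=0.
\end{equation}

Put $W=E_{s,k}L^2_0(X_s)$. Since $E_{s,k}$ preserves means, $E_{s,k}L^2(X_s)$ is
the orthogonal sum of $W$ and the constants. We thus have an orthogonal
decomposition
\[f=\beta+f_1+f_2,\qquad f_1\in W,\qquad f_2\perp E_{s,k}L^2(X_s),\]
in which $\|f_1\|,\|f_2\|\le\sqrt\beta$. We treat $f_1$ by the random walk and
$f_2$ by averaging.

The group $\langle A\rangle$ is transitive on $X_s$, and $|X_s|\le n^{s+2}$. By
Lemma~\ref{lem:gap}, $L_0^2(X_s)$ has a basis of eigenfunctions of $P$ with
eigenvalues in $[0,1-n/\ell]$. Their images under $E_{s,k}$ span $W$, and each
image is zero or an eigenfunction with the same eigenvalue. As $P$ is
self-adjoint on $L^2(X_k)$, its restriction to $W$ has norm at most $1-n/\ell$.
Hence
\begin{equation}\label{eq:low}
\|P^\ell E_{k,m}f_1\|=\|E_{k,m}P^\ell f_1\|\le\|P^\ell f_1\|
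\le\exp(-n)\sqrt\beta.
\end{equation}

The function $f_2$ is orthogonal to $E_{s,k}\phi$ for every $\phi$ supported on
the triples with a given pair $(x,y)$. So each function $T\mapsto f_2(T,x,y)$
satisfies the hypothesis of Lemma~\ref{lem:slice}. Applying that lemma and
averaging over $(x,y)$, we obtain
\begin{equation}\label{eq:high}
\|P^\ell E_{k,m}f_2\|\le\|E_{k,m}f_2\|\le\eta\sqrt\beta,
\qquad\text{where }\eta=\exp\left(-\frac{s(m-k)}{2m}\right).
\end{equation}

The constant part of $f$ contributes $\delta\beta$ to the left side of
\eqref{eq:zero}. By \eqref{eq:low}, \eqref{eq:high} and Cauchy--Schwarz,
\[\delta\beta\le(\exp(-n)+\eta)\sqrt{\delta\beta}\le2\eta\sqrt{\delta\beta},\]
where we used $s\le n$. Thus $\delta\beta\le4\eta^2$, as claimed.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}
From now on we set
\begin{equation}\label{eq:params}
s=\lceil24\log n\rceil,\qquad\ell=4n^{2s+7}\le4n^{48\log n+9}.
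\end{equation}
Every value of $k$ below is at least $s$. Hence taking $n$ large makes $k$
large as well.

The next proposition is one round of the iteration.
Proposition~\ref{prop:few} increases the number of fixed points at the expense
of density, and Proposition~\ref{prop:amp} restores the density while keeping a
quarter of the increase.

\begin{prop}\label{prop:growth}
Let $n$ exceed a suitable absolute constant. Let $A\subseteq\Sym(n)$ satisfy
$A=A^{-1}$, $e\in A$ and $|A|\le n^2$, and let $\langle A\rangle$ be
$(s+2)$-transitive. Suppose that $s\le k\le n-2$, $L\ge\ell$ and
\[\beta(k,L)\le\frac1{4k}.\]
Then either $A^{10kL}$ contains a $3$-cycle, or there is an integer $k'$ with
\begin{equation}\label{eq:step}
k\left(1+\frac{\log k}{12\log n}\right)\le k'\le n-2,
\qquad\beta(k',10kL)\le\frac1{4k'}.
\end{equation}
\end{prop}
\begin{proof}
Put
\[\lambda=\frac{\log k}{\log n}\le1,\qquad
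u=\min\left(n,\ k+\lfloor\lambda k/3\rfloor\right)\le\frac{4k}3.\]
Then $2^kn^{u-k}\le2^kk^{k/3}$. On the other hand,
$\log(\lfloor k/2\rfloor!)=(\frac12+o(1))k\log k$ as $k\to\infty$. So
\eqref{eq:room} holds for $n$ large, and Proposition~\ref{prop:few} applies. If
$u=n$, it gives a $3$-cycle in $A^{8kL}\subseteq A^{10kL}$, and we are done.

Assume that $u<n$, so that $u=k+\lfloor\lambda k/3\rfloor$. Put
\[m=u-3,\qquad k'=k+\lceil\lambda k/12\rceil.\]
Then $m-k'\ge\lambda k/4-5$. This is positive for $n$ large, because
$\lambda k\ge24\log k$. Thus $s\le k'\le m\le n-2$. Using $s\ge24\log n$,
$m\le4k/3$ and $k\ge24\log n$, we find that
\[\frac{s(m-k')}m\ge\frac{18\log n}k\left(\frac{\lambda k}4-5\right)
=\frac92\log k-\frac{90\log n}k\ge\frac92\log k-4.\]
By \eqref{eq:few}, $1-\beta(m,8kL)\ge u^{-3}$. Apply Proposition~\ref{prop:amp}
with $k'$ in place of $k$ and $8kL$ in place of $L$. It yields
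\[\beta(k',8kL+2\ell)\le4u^3\exp(4)\,k^{-9/2}\ll k^{-3/2}.\]
Since $k'\le4k/3$, the left side is at most $1/(4k')$ for $n$ large. Finally,
$8kL+2\ell\le10kL$, and so \eqref{eq:step} holds.
\end{proof}

It remains to iterate and to keep track of the lengths.

\begin{proof}[Proof of the Main Theorem]
It is enough to prove the explicit bound for $n$ large, as the remaining values
of $n$ affect only the implied constant. Let $A_0$ generate $G$. Removing
generators cannot decrease the diameter, so we may assume that no proper subset
of $A_0$ generates $G$. Then $|A_0|\le\log|G|/\log2$. Hence
$A=A_0\cup A_0^{-1}\cup\{e\}$ has at most $n^2$ elements. Also $s+2\le n-2$, so
$G$ is $(s+2)$-transitive.

Put $k_0=s$ and $L_0=\ell$. Since $\ell\ge n^{s+1}$, Lemma~\ref{lem:basic}(c)
gives $\beta(k_0,L_0)=0$. Apply Proposition~\ref{prop:growth} repeatedly. When
its second alternative holds for $(k_i,L_i)$, we put $k_{i+1}=k'$ and
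$L_{i+1}=10k_iL_i$. The integers $k_i$ increase strictly and are at most $n-2$.
So we reach an index $t$ for which $A^{10k_tL_t}$ contains a $3$-cycle.

We have $\log(1+x)\ge12x/13$ for $0\le x\le1/12$. Thus \eqref{eq:step} implies
that
\[\log\frac{k_{i+1}}{k_i}\ge\frac{\log k_i}{13\log n}\qquad(0\le i<t).\]
Consequently, for $n$ large,
\[\log\frac{L_{i+1}}{L_i}=\log(10k_i)\le\frac{14}{13}\log k_i
\le14\log n\cdot\log\frac{k_{i+1}}{k_i}.\]
Summing over $i<t$ gives $\log(L_t/\ell)\le14(\log n)^2$. By
\eqref{eq:params}, our $3$-cycle is a product of at most
\[10n\ell\,n^{14\log n}\le40n^{62\log n+10}\]
elements of $A$.

By Lemma~\ref{lem:basic}(c), its conjugates by elements of $A^{n^3}$ include
every $3$-cycle. Every even permutation is a product of at most $n$ cycles of
length $3$. If $G=\Sym(n)$, then $A$ contains an odd permutation, and one more
factor suffices for the other coset. Therefore
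\[\diam(\Gamma(G,A_0))\le n\left(40n^{62\log n+10}+2n^3\right)+1
\le n^{63\log n}\]
for $n$ large.
\end{proof}

The construction of the $3$-cycle used only that $\langle A\rangle$ is
$(s+2)$-transitive. It therefore also recovers, with a worse constant,
Wielandt's theorem \cite{Wie} that a permutation group of degree $n$ not
containing $\Alt(n)$ is at most $O(\log n)$-transitive.

The quantity $(\log n)^2$ arises twice in the proof: in $\log\ell$, which pays
for mixing on $X_s$, and in the total cost of the rounds. Both would have to be
reduced for this method to give a bound of $n^{o(\log n)}$.

\begin{proof}[Proof of Corollary~\ref{cor:transitive}]
Let $S$ be a non-abelian composition factor of $G$, and put $d=\mu(S)$. We first
check that $d\le n$. Take a subgroup $H\le G$ of least order having $S$ as a
quotient, and a point $\alpha$ moved by $H$. By minimality, the stabilizer
$H_\alpha$ maps to a proper subgroup of $S$. The index of that subgroup is at
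most $[H:H_\alpha]\le n$.

If $S$ is alternating, then $S\cong\Alt(d)$, and the Main Theorem gives
$\diam(S)\le d^{O(\log d)}$. Otherwise we use the faithful primitive action of
$S$ on $d$ points. By Mar\'oti's theorem \cite[Thm.~1.1]{Mar}, a non-abelian
simple primitive group of degree $d$ has order less than $d^{1+\log d/\log 2}$,
unless it is alternating or one of $M_{11}$, $M_{12}$, $M_{23}$, $M_{24}$. So
$\diam(S)\le|S|\le d^{O(\log d)}$ in this case too. Theorem~\ref{thm:EMST} now
applies with $\theta=O(\log n)$.
\end{proof}

\end{document}
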